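\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,xcolor}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\defn}[1]{\emph{\color{blue}#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\title{Real-Rootedness of the $h^*$-Polynomial of Large Birkhoff Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Flow polytopes, Birkhoff polytope, magic squares, $h^*$-polynomial, real-rootedness, log-concavity, $\gamma$-positivity.}

\begin{document}

\begin{abstract}
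Stanley conjectured, and Athanasiadis proved, that the $h^*$-polynomial of the Birkhoff polytope $B_n$ is unimodal. For $n=3$ and $n=4$ this polynomial has nonreal zeros. We prove that for every sufficiently large $n$ all of its zeros are real and simple. In particular it is ultra log-concave and $\gamma$-positive. We exhibit the required sign changes of the Ehrhart series in three ranges. The first range is treated by counting contingency tables, the second by an integral over a torus, and the third by the Todd operator and the slicing theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work concerns the $h^*$-polynomials of flow polytopes. Gonz\'alez D'Le\'on, Morales, Philippe, Tamayo Jim\'enez and Yip \cite{GMPTY} showed that the $h^*$-polynomial of the flow polytope of the $s$-oruga graph counts Stirling $s$-permutations by descents. Descent polynomials of this kind satisfy recurrences, and the recurrences force their zeros to be real \cite{Bre89}. For the most classical flow polytope, that of the complete bipartite graph, no comparable recurrence is available. We locate the zeros of its $h^*$-polynomial by other means.

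\subsection{Magic squares and the Birkhoff polytope}

The \defn{Birkhoff polytope} $B_n$ is the set of $n\times n$ doubly stochastic matrices. It is the flow polytope of $K=K_{n,n}$ with netflow $1$ at each row and $-1$ at each column, and its dimension is $d=(n-1)^2$. Its Ehrhart polynomial $H(t)$ counts the $n\times n$ nonnegative integer matrices whose rows and columns all sum to $t$. We write
\[
R(z)=\sum_{t\ge0}H(t)z^t=\frac{h_n^*(z)}{(1-z)^{d+1}} .
\]
Settling a conjecture of Anand, Dumir and Gupta, Stanley \cite{Sta73} proved that $H(-1)=\dots=H(1-n)=0$ and that $h^*_n$ is palindromic of degree $2D$, where $D=\binom{n-1}{2}$. He conjectured that $h_n^*$ is unimodal \cite{Sta83}, and Athanasiadis \cite{Ath05} proved this.

We know of no earlier proof of log-concavity or $\gamma$-positivity for infinitely many $n$, and the general theory does not supply one. Ferroni \cite{Fer26} showed that Gorenstein polytopes with the integer decomposition property need not have log-concave $h^*$-polynomials. Gorenstein polytopes with a flag unimodular triangulation are $\gamma$-positive (see Liu and Tang \cite{LT26}), but $B_n$ has no such triangulation for $n\geq 3$, because its face $B_3$ has none. The closest positive result we know is due to Liu and Zhang \cite{LZ26}. It concerns a variation of the Morris constant term that arises in computing $H(t)$, rather than $H(t)$ itself.

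\subsection{The zeros of \texorpdfstring{$h_n^*$}{h*}}

Small cases are discouraging. Both
\[
h_3^*=1+z+z^2\qquad\text{and}\qquad h_4^*=(1+z)^6+8z(1+z)^4+40z^2(1+z)^2
\]
have nonreal zeros. Our main result is that this happens only finitely often.

\begin{theorem}[{\bf Real-rootedness}]\label{thm:main}
There is an $n_0$ such that for all $n\ge n_0$ the polynomial $h_n^*$ has $(n-1)(n-2)$ distinct negative real zeros.
\end{theorem}

\begin{corollary}\label{cor:main}
For $n\ge n_0$ the polynomial $h_n^*$ is ultra log-concave, and all its $\gamma$-coefficients are positive. As $n\to\infty$, the empirical distribution of $\log(-z)$ over its zeros $z$ tends to the Cauchy law with density $1/(\pi^2+x^2)$.
\end{corollary}

We have not computed $n_0$, and we make no claim about the intermediate values of $n$.

By palindromicity it is enough to find $D$ sign changes of $R$ on $[-1,0]$. Asymptotic formulas for $H(t)$, such as those of Canfield and McKay \cite{CM10} or Barvinok and Hartigan \cite{BH12}, do not suffice. Near $z=-1$ the value $R(z)$ is smaller than the largest terms of its series by a factor $e^{-cn^2}$ or less, so a relative error $o(1)$ in $H(t)$ says nothing about its sign.

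We compare $R$ with an explicit function. Let $\alpha_0$ be the leading coefficient of $H$. For $\sigma\ge0$ and $m\in\ZZ$ put
\[
\gamma=\frac{\alpha_0\,d!}{n^{d+1}},\qquad
M(\omega)=\frac{e^{n^2\omega/2}}{(2\sinh(\omega/2))^{d+1}}=\frac{e^{(n-1)\omega}}{(1-e^{-\omega})^{d+1}},\qquad
\omega_m=\frac{\sigma+(2m+1)\pi i}{n}.
\]
Note that $M(\omega_{-1})=\overline{M(\omega_0)}$. The estimate we aim for is
\begin{equation}\label{eq:star}
\bigl|R(-e^{-\sigma})-2\gamma\re M(\omega_0)\bigr|\le\gamma\,|M(\omega_0)|.
\end{equation}
Theorem~\ref{thm:main} rests on the following three statements, each valid for large $n$.
\begin{enumerate}
\item {\bf (Theorem~\ref{thm:first})} For any fixed $\Lambda$, the first $\lceil\Lambda n\rceil$ sign changes of $R$ occur where they should.
\item {\bf (Theorem~\ref{thm:todd})} For some $\delta_1>0$, the estimate \eqref{eq:star} holds for $0\le\sigma\le\delta_1\sqrt n$.
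\item {\bf (Theorem~\ref{thm:torus})} For some $\delta_2>0$, it holds for $\delta_1\sqrt n\le\sigma\le\delta_2n$.
\end{enumerate}

Several of the ideas are borrowed. Reading off a sign from one dominant term goes back to Hutchinson \cite{Hut23}. Poisson summation is the classical way to locate the zeros of Eulerian polynomials. The function $M$ is the Hilbert series of a polynomial ring up to a shift, so \eqref{eq:star} says that $B_n$ behaves like an $n$th Veronese module (compare \cite{BW09}). The torus integral is a form of the one in \cite{CM10}.

\medskip\noindent{\bf Structure of the paper.}
Section~\ref{sec:prelim} collects counting results and integral estimates. Sections~\ref{sec:first}, \ref{sec:todd} and~\ref{sec:torus} prove the three statements above. Section~\ref{sec:count} counts the sign changes, and Section~\ref{sec:further} lists what remains open. Throughout, $n$ is large, and $c,C$ denote positive absolute constants that may change from line to line. A subscript $L$ allows dependence on a parameter $L$.

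\section{Contingency tables and integrals over \texorpdfstring{$K_{n,n}$}{K(n,n)}}\label{sec:prelim}

\subsection{Background on contingency tables}

\defn{Good's estimate} for $H(t)$ is
\[
G(t)=\binom{n+t-1}{t}^{2n}\Big/\binom{n^2+nt-1}{nt}.
\]

\begin{theorem}[\cite{GM08}, {\cite[Theorem 1]{CM10}}]\label{thm:GMCM}
As $n\to\infty$ we have $H(t)/G(t)\to e^{1/2}$, uniformly for $1\le t\le n^{1/3}$ and, for each fixed $\varepsilon>0$, uniformly for $t\ge\varepsilon n$.
\end{theorem}

The next inequality is surely known.

\begin{lemma}\label{lem:lower}
We have $H(t)\ge G(t)$ for all $t\ge0$. Consequently $\gamma\ge\Gamma:=(2\pi n)^{-(n-1)}$.
\end{lemma}

\begin{proof}
For $\lambda\vdash nt$ let $K_\lambda$ be the Kostka number of shape $\lambda$ and content $(t^n)$. The RSK correspondence gives
\[
\sum_\lambda K_\lambda^2=H(t),\qquad \sum_\lambda K_\lambda s_\lambda(1^n)=\binom{n+t-1}{t}^n,\qquad \sum_\lambda s_\lambda(1^n)^2=\binom{n^2+nt-1}{nt}.
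\]
The first claim is now the Cauchy--Schwarz inequality. Letting $t\to\infty$ gives $\alpha_0\ge(n^2-1)!\,/\bigl((n-1)!^{2n}n^{n^2-1}\bigr)$. Stirling's formula turns this into $\gamma\ge(e^{11/6}+o(1))\Gamma$.
\end{proof}

\subsection{Two integral estimates}

We use Ball's geometric form of the Brascamp--Lieb inequality.

\begin{theorem}[\cite{Bal89}]\label{thm:BL}
Let $\ell_1,\dots,\ell_m$ be linear forms of equal norm on a Euclidean space of dimension $k$, with $\sum_i\ell_i(x)^2=|x|^2$, and let $p=m/k$. Then for every measurable $f\ge0$,
\[
\int\prod_if(\ell_i(x))\,dx\le\Bigl(\sqrt p\int_\RR f^p\Bigr)^k .
\]
\end{theorem}

We index matrix entries by the edges $e$ of $K$, and write $\|\cdot\|$ for the largest absolute value of an entry. Let $U$ be the space of real matrices of the form $(a_i+b_j)$, and let $V\subset U$ be the subspace where the entries sum to zero, or equivalently where the trace vanishes. Then $\dim V=N:=2n-2$ and $n^2=d+1+N$. Both spaces carry the Euclidean measure.

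The lattice $U\cap\ZZ^{n\times n}$ has covolume $n^{n-1}$, the square root of the number of spanning trees of $K$. The trace maps this lattice onto $\ZZ$, and the constant matrix of trace $1$ has Euclidean norm $1$. So $V\cap\ZZ^{n\times n}$ also has covolume $n^{n-1}$. We put
\[
\kappa=(2\pi)^{-N}n^{-(n-1)},\qquad\text{so that}\qquad\kappa\,(2\pi)^{N/2}=\Gamma .
\]
For a matrix $\eta=(a_i+b_j)$ we have $\eta_{11}=\eta_{1k}+\eta_{k1}-\eta_{kk}$ for every $k\ne1$. By symmetry,
\begin{equation}\label{eq:large}
\text{if }\|\eta\|\ge L,\text{ then at least $n-1$ entries satisfy }|\eta_e|\ge L/3 .
\end{equation}
This also holds for entries in $\RR/2\pi\ZZ$, with $|\cdot|$ the distance to $0$.

\begin{lemma}\label{lem:tail}
Let $E_a(\eta)=\prod_e(1+\eta_e^2)^{-a}$.
\begin{enumerate}
\item[(a)] For $L>0$ we have $\kappa\int_{V\cap\{\|\eta\|\ge L\}}E_{1/3}\le(C/L)^{(n-1)/2}\,\Gamma$.
\item[(b)] For $0\le j\le n/10$ we have $\kappa\int_V\max(1,\|\eta\|)^jE_{1/2-1/n}\le C^{j+1}\Gamma$.
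\end{enumerate}
\end{lemma}

\begin{proof}
Theorem~\ref{thm:BL} applies to the entries of $\eta\in V$, with $p=n^2/N$. For $a\in[\frac1{12},\frac12]$ we have $\sqrt p\int(1+x^2)^{-ap}dx=\sqrt{\pi/a}\,(1+O(1/n))$, so $\int_VE_a\le C(\pi/a)^{N/2}$.

For (a), write $E_{1/3}=E_{1/4}E_{1/12}$, and note that $E_{1/4}\le(L/3)^{-(n-1)/2}$ by \eqref{eq:large}. For (b), let $L_0\geq 1$ be at least the constant in (a). The region $\|\eta\|\le L_0$ contributes at most $CL_0^j\Gamma$. By (a), the shell $2^lL_0\le\|\eta\|\le2^{l+1}L_0$ contributes at most $(2L_0)^j2^{l(j-(n-1)/2)}\Gamma$. Sum over $l\ge0$.
\end{proof}

\section{The first sign changes}\label{sec:first}

\subsection{Tables of intermediate density}

Theorem~\ref{thm:GMCM} leaves a gap between $n^{1/3}$ and $\varepsilon n$. In this gap we need only an upper bound, but its constant matters.

\begin{proposition}\label{prop:upper}
There is an $\varepsilon_0>0$ such that $\log\bigl(H(t)/G(t)\bigr)\le0.4\,n/t+C$ for $n^{1/3}\le t\le\varepsilon_0n$.
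\end{proposition}

\begin{proof}
Put $\lambda=t/n$ and $t^*=t(1+\lambda)$. Let $p$ and $p_0$ be $H(t)$ and $G(t)$ divided by $\binom{n+t-1}{t}^n$. Stirling's formula gives
\begin{equation}\label{eq:p0}
p_0=\sqrt n\,(2\pi t^*)^{-(n-1)/2}\exp\Bigl(-\frac{n}{12t}+O(1)\Bigr).
\end{equation}
The number $p$ is the probability that $n$ independent uniform weak compositions of $t$ add up to $(t,\dots,t)$. Hence $p\le\int|\varphi(\theta)|^n$, where the integral is over $(\RR/2\pi\ZZ)^n$ with its probability measure. Here $\varphi(\theta)=\mathsf h_t(e^{i\theta_1},\dots,e^{i\theta_n})/\mathsf h_t(1^n)$, with $\mathsf h_t$ the complete symmetric polynomial.

Expanding $\mathsf h_t$ in power sums gives $\varphi=\EE\prod_km_k^{Z_k}$. Here $m_k=\frac1n\sum_je^{ik\theta_j}$, and $Z_k$ is the number of $k$-cycles in a permutation of $[t]$ chosen with probability proportional to $n^{\#\text{cycles}}$. Put
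\[
a_k=\frac{1-|m_k|^2}{2}=\frac1{n^2}\sum_{j<l}\bigl(1-\cos k(\theta_j-\theta_l)\bigr),\qquad Y=\sum_kZ_ka_k .
\]
Then $|m_k|\le e^{-a_k}$, so $|\varphi|\le\EE e^{-Y}$. Also $0\le a_k\le k^2a_1$ and $a_1\leq 1/2$.

We use standard facts on this Ewens measure \cite{ABT03}. With $\pi_k=\prod_{i<k}\frac{t-i}{n+t-1-i}\le\lambda^k$ (and $\pi_k=0$ for $k>t$),
\[
e_k:=\EE Z_k=\frac nk\pi_k,\qquad\EE Z_kZ_l=\delta_{kl}e_k+\frac{n^2}{kl}\pi_{k+l},\qquad\sum_kk^2e_k=\frac{nt^*}{n+1}.
\]
The permutation can be built in $t$ independent insertions, each of which joins an existing cycle with probability at most $\lambda$.

\emph{Step 1: the region $a_1>A/t$.} If $Z_1<t/2$, then at least $t/4$ insertions joined an existing cycle. This has probability at most $2^t\lambda^{t/4}\le e^{-t}$ when $\varepsilon_0$ is small. So $|\varphi|\le2e^{-ta_1/2}$, and in this region $|\varphi|^n\le2^ne^{-nA/4}e^{-nta_1/4}$. The complete graph $K_n$ contains $\lfloor n/2\rfloor$ edge-disjoint spanning trees, and the differences $\theta_j-\theta_l$ along a tree are independent and uniform. H\"older's inequality therefore gives $\int e^{-nta_1/4}\le(C/\sqrt t)^{n-1}$. We fix an absolute constant $A$ so large that this region contributes at most $p_0$.

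\emph{Step 2: the variance of $Y$.} From now on $a_1\le A/t$, so that $\mu:=\EE Y\le2A$. For $k,l\ge2$ we have $0\le\pi_k\pi_l-\pi_{k+l}\le(2kl/t)\pi_k\pi_l$. (The upper bound follows from the product formula if $k+l\le t/2$, and is trivial otherwise.) Since $Y=ta_1+\sum_{k\ge2}Z_k(a_k-ka_1)$,
\[
\Var Y\le a_1^2\Bigl(\sum_{k\ge2}k^4e_k+\frac2t\Bigl(\sum_{k\ge2}k^3e_k\Bigr)^2\Bigr)\le Ca_1^2t\lambda\le\frac Cn .
\]
As $Y\ge0$, Taylor's formula gives $\EE e^{-Y}\le e^{-\mu}+\frac12\Var Y$. Hence $|\varphi|^n\le Ce^{-n\mu}$, where
\[
n\mu=\frac1n\sum_{j<l}W(\theta_j-\theta_l),\qquad W(x)=\sum_ke_k(1-\cos kx)\ge0.9\,t(1-\cos x).
\]

\emph{Step 3: lifting to $\RR^n$.} Let $\theta_*=\arg m_1$, and lift the $\theta_j$ to $[\theta_*-\pi,\theta_*+\pi)$. Since $|m_1|\to1$, at least $0.9n$ of them lie within $0.1$ of $\theta_*$. Define $\widetilde W(x)$ to be $W(x)$ for $|x|\le1$, to be $0.2t$ for $1<|x|<2\pi$, and to be $+\infty$ otherwise.

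We claim that $\sum_{j<l}W(\theta_j-\theta_l)\ge\sum_{j<l}\widetilde W(\theta_j-\theta_l)$. We have $W(x)\ge0.4t$ for $1\le|x|\le2\pi-1$. So a pair can have $W<\widetilde W$ only if both of its points are at distance more than $\pi-1$ from $\theta_*$. Such a point lies in at most $0.1n$ such pairs, each with deficit at most $0.2t$. It also lies in at least $0.9n$ pairs with points near $\theta_*$, each with surplus at least $0.2t$. The claim follows.

Now apply Theorem~\ref{thm:BL} to the forms $(\theta_j-\theta_l)/\sqrt n$ on the hyperplane $\sum\theta_j=0$, with exponent $n/2$. The measure $d\theta_1\cdots d\theta_{n-1}$ on $\{\theta_n=0\}$ is $\sqrt n$ times the Euclidean measure on this hyperplane. So the region $a_1\le A/t$ contributes at most
\[
C\sqrt n\,\Bigl(\frac1{2\pi\sqrt2}\int_\RR e^{-\widetilde W(x)/2}\,dx\Bigr)^{n-1}.
\]
We have $W(x)\ge A_2x^2/2-A_4x^4/24$, where $A_2=nt^*/(n+1)$ and $A_4=\sum k^4e_k=(1+O(\lambda))t$. By Laplace's method the last integral is at most
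\[
\sqrt{4\pi/A_2}\,\Bigl(1+\frac{1+O(\lambda)+o(1)}{4t}\Bigr).
\]
Comparing with \eqref{eq:p0} gives $\log(p/p_0)\le\bigl(\frac14+\frac1{12}+O(\varepsilon_0)+o(1)\bigr)n/t+C$.
\end{proof}

\subsection{Dominant terms and theta functions}

Let $r_t=H(t+1)/H(t)$.

\begin{lemma}\label{lem:ratios}
There is an $\varepsilon>0$ such that $r_{t-1}\ge16r_t$ for $1\le t\le\varepsilon n$. Moreover, uniformly for $t\ge\varepsilon n/2$,
\begin{equation}\label{eq:rt}
r_t=(1+o(1))\Bigl(\frac{n+t-1/2}{t+3/2}\Bigr)^n .
\end{equation}
In particular $r_t\le(1+o(1))r_s$, uniformly for $t\ge s\ge0$.
\end{lemma}

\begin{proof}
We have
\[
\frac{G(t+1)}{G(t)}=\Bigl(\frac{n+t}{t+1}\Bigr)^{2n}\prod_{i=1}^n\frac{nt+i}{n^2+nt+i-1}.
\]
Together with Theorem~\ref{thm:GMCM}, this gives \eqref{eq:rt}. It also gives
\[
Q(t):=\frac{G(t)^2}{G(t-1)G(t+1)}\ge e^{-2}\Bigl(\frac{t+1}t\Bigr)^{2n}\prod_{i=1}^n\frac{nt-n+i}{nt+i}.
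\]
Thus $Q(1)\ge e^{-2}4^n/\binom{2n}{n}\to\infty$. For $t\ge2$ the factors of the product increase with $i$, and comparison with an integral gives
\[
\log Q(t)\ge-2+n(t-1)\log\frac{t^2}{t^2-1}\ge\frac{n(t-1)}{t^2}-2 .
\]
By Lemma~\ref{lem:lower},
\[
\frac{r_{t-1}}{r_t}\ge Q(t)\,\frac{G(t-1)}{H(t-1)}\,\frac{G(t+1)}{H(t+1)} .
\]
For $t+1\le n^{1/3}$ this tends to infinity, by Theorem~\ref{thm:GMCM}. For larger $t\le\varepsilon_0n/2$, that theorem and Proposition~\ref{prop:upper} show that its logarithm is at least $0.1\,n/t-C$. This exceeds $\log16$ if $t\le\varepsilon n$ with $\varepsilon$ small.
\end{proof}

\begin{theorem}\label{thm:first}
Fix $\Lambda\ge1$, and let $T=\lceil\Lambda n\rceil$ and $x_k=(r_{k-1}r_k)^{-1/2}$. For large $n$ we have $0<x_1<\dots<x_T<1$, and $(-1)^kR(-x_k)>0$ for $1\le k\le T$. Moreover $x_T=(1+o(1))\bigl(\frac{T+1}{n+T-1}\bigr)^n$.
\end{theorem}

\begin{proof}
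The ordering of the $x_k$ and the formula for $x_T$ follow from Lemma~\ref{lem:ratios}. Put $b_j=H(k+j)x_k^j/H(k)$, with $b_j=0$ for $j<-k$. We must show that $\sum_j(-1)^jb_j>0$.

If $k\le\varepsilon n$, then $b_{\pm1}\le1/4$. The last statement of Lemma~\ref{lem:ratios} then gives $b_j\le0.26^{|j|}$. So $b_0=1$ exceeds the sum of all the other terms.

For $\varepsilon n<k\le T$, it suffices to consider sequences with $k/n\to\lambda\in[\varepsilon,\Lambda]$. By \eqref{eq:rt}, for each fixed $j$ we have $b_j\to q^{j^2}$, where $q=\exp\bigl(-\frac1{2\lambda(1+\lambda)}\bigr)$. By Lemma~\ref{lem:ratios} again, the $b_j$ decay geometrically, uniformly in $n$. So the sum tends to
\[
\sum_{j\in\ZZ}(-1)^jq^{j^2}=\prod_{l\ge1}\frac{1-q^l}{1+q^l}>0.\qedhere
\]
\end{proof}

\section{The Todd operator and the sign changes near \texorpdfstring{$-1$}{-1}}\label{sec:todd}

\subsection{Background on volume functions}

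For a connected spanning subgraph $F\subseteq K$, let $T_F(\mathbf b)$ be the volume of the polytope of nonnegative matrices supported on $F$ with margins $\mathbf b$. Volumes are normalized so that a fundamental cell of the lattice has volume $1$. Let $\partial_e$ be the derivative in the direction of the margins of the matrix unit $e$, and put $\partial_S=\prod_{e\in S}\partial_e$.

The hyperplanes spanned by these directions cut the cone of margins into open regions. Fix a region $\mathfrak c$ whose closure contains the all-ones vector $\one$. On $\mathfrak c$ the function $T_K$ is a homogeneous polynomial $v$ of degree $d$, and $v(\one)=\alpha_0$. On $\mathfrak c$ we have $\partial_Sv=T_{K-S}$ if $K-S$ is connected, and $\partial_Sv=0$ otherwise. Since the system is unimodular, the number of lattice points with integer margins $\mathbf b\in\overline{\mathfrak c}$ is $\prod_e\frac{\partial_e}{1-e^{-\partial_e}}\,v(\mathbf b)$. For these facts see \cite{DM88,BV97}.

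Write $q(x)=\frac{x/2}{\sinh(x/2)}$, and let $Q_j$ be the part of degree $j$ of $\prod_eq(x_e)$. The operator $\prod_ee^{\partial_e/2}$ translates by $\frac n2\one$. So with $u=t+n/2$,
\begin{equation}\label{eq:todd}
H(t)=\sum_{j=0}^d\alpha_ju^{d-j},\qquad\alpha_j=\bigl(Q_j(\partial)v\bigr)(\one).
\end{equation}

We also need the slicing theorem of Klartag and Lehec, in the equivalent form for functions \cite{Bal88}.

\begin{theorem}[\cite{KL25}]\label{thm:slicing}
Every log-concave probability density $f$ on $\RR^j$ with covariance matrix $\Sigma$ satisfies $\sup f\le C^j(\det\Sigma)^{-1/2}$.
\end{theorem}

\subsection{A bound for all coefficients}

\begin{lemma}\label{lem:faces}
If $|S|=j$, then $0\le\partial_Sv(\one)\le(Cn)^j\alpha_0$.
\end{lemma}

\begin{proof}
We may assume that $K-S$ is connected. Then the entries indexed by $S$ are part of a system of lattice coordinates. So for $\mathbf b\in\mathfrak c$, the ratio $\partial_Sv(\mathbf b)/v(\mathbf b)$ is the density at $0$ of these entries in a uniformly random matrix with margins $\mathbf b$. This density is log-concave. Apply Theorem~\ref{thm:slicing} and let $\mathbf b\to\one$. We obtain $\partial_Sv(\one)\le C^j\alpha_0(\det\Sigma_S)^{-1/2}$, where $\Sigma_S$ is the principal submatrix on $S$ of the covariance matrix $\Sigma$ of $B_n$.

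The group $\mathfrak S_n\times\mathfrak S_n$ acts absolutely irreducibly on the space of matrices with zero margins. Hence $\Sigma=\nu\Pi$ for a scalar $\nu$, where $\Pi$ is the orthogonal projection onto this space. Gaussians maximize entropy, so the Euclidean volume $n^{n-1}\alpha_0$ of $B_n$ is at most $(2\pi e\nu)^{d/2}$. With Lemma~\ref{lem:lower} this gives $\nu\ge c/n^2$.

Let $\tau$ count spanning trees. The transfer current theorem \cite{BP93} gives $\det\Pi_S=\tau(K-S)/\tau(K)$. A connected proper spanning subgraph of $K$ has a row and a column at distance $3$. Joining them multiplies $\tau$ by one plus their effective resistance, hence by at most $4$. Therefore $\det\Pi_S\ge4^{-j}$.
\end{proof}

Next we rewrite arbitrary derivatives in terms of squarefree ones, as is usual in toric intersection theory. A suitable weighting keeps the cost exponential.

\begin{lemma}\label{lem:moving}
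For any edges $e_1,\dots,e_j$ we have $|\partial_{e_1}\cdots\partial_{e_j}v(\one)|\le(Cn)^j\alpha_0$.
\end{lemma}

\begin{proof}
If $S$ has $s_i$ edges in row $i$, put
\[
w(S)=\prod_i\frac{n^{s_i}}{n(n-1)\cdots(n-s_i+1)}\in[1,e^{|S|}].
\]
Let $\Omega$ be the maximum of $w(S)\,\partial_Sv(\one)$ over $|S|=j$. We show by induction on $l$ that
\[
w(S)\,|\partial_{e_1}\cdots\partial_{e_l}\partial_Sv(\one)|\le4^l\Omega\qquad\text{whenever }|S|=j-l .
\]
The case $l=j$ and Lemma~\ref{lem:faces} then finish the proof.

The claim is clear if $l=0$ or if $K-S$ is disconnected. Otherwise take a shortest path in $K-S$ between the endpoints of $e_l$. Then $\partial_{e_l}=\sum_f\pm\partial_f$, summed over the edges $f$ of the path. The ratio $w(S)/w(S\cup f)$ is $1/n$ times the degree in $K-S$ of the row of $f$. Each column is adjacent to at most two rows of a shortest path, and each row meets at most two edges of the path. So these ratios add up to at most $4$, and the induction hypothesis applies.
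\end{proof}

The Laplace transform of $H$ in the variable $u$ is
\[
\widehat R(s)=\sum_j\alpha_j(d-j)!\,s^{j-d-1}=\frac{\alpha_0d!}{s^{d+1}}\sum_jb_js^j,\qquad b_j=\frac{\alpha_j(d-j)!}{\alpha_0d!}.
\]

\begin{proposition}\label{prop:crude}
For all $s$ we have $\sum_j|b_j||s|^j\le2e^{C|s|^2}$.
\end{proposition}

\begin{proof}
Let $1\le j\le d$ and $\rho=\sqrt j/n\le1$. The absolute values of the coefficients of $Q_j$ add up to at most
\[
\rho^{-j}\Bigl(\frac{\rho/2}{\sin(\rho/2)}\Bigr)^{n^2}\le(Cn^2/j)^{j/2}.
\]
Use \eqref{eq:todd}, Lemma~\ref{lem:moving} and $(d-j)!/d!\le(e/d)^j$. We get $|b_j|\le(C/j)^{j/2}$, so $|b_j||s|^j\le2^{-j}e^{C|s|^2}$.
\end{proof}

\subsection{The coefficients of low order}

\begin{lemma}\label{lem:fourier}
For $0\le j\le n/10$,
\[
\alpha_j(d-j)!\,n^{j-d-1}=\kappa\int_V\frac{Q_j\bigl((1+i\eta_e)_e\bigr)}{\prod_e(1+i\eta_e)}\,d\eta .
\]
\end{lemma}

\begin{proof}
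The Laplace transform of $T_K$ at $x\in U\otimes\mathbb C$ is $\prod_ex_e^{-1}$. Take $x_e=1+i\xi_e$ with $\xi\in U$. By \eqref{eq:large} and Theorem~\ref{thm:BL}, the inversion integral remains absolutely convergent after $j$ differentiations. Hence $T_K$ is of class $C^j$, and
\[
\alpha_j=\frac{\kappa}{2\pi}\int_U\frac{Q_j(x)\,e^{\tr x}}{\prod_ex_e}\,d\xi .
\]
Write $\xi_e=\mu+\eta_e$ with $\eta\in V$, so that $d\xi=n\,d\mu\,d\eta$. With $\omega=1+i\mu$ we have $\tr x=n\omega$. The integral of $Q_j(x)/\prod_e x_e$ over $\eta$ is holomorphic for $\re\omega>0$ and homogeneous of degree $j-d-1$ in $\omega$. It remains to use $\frac1{2\pi}\int e^{n\omega}\omega^{j-d-1}d\mu=n^{d-j}/(d-j)!$.
\end{proof}

\begin{proposition}\label{prop:Rhat}
For $|s|\le c\sqrt n$ we have $e^{ns/2}\widehat R(s)=\gamma M(s/n)\bigl(1+O(|s|/\sqrt n)\bigr)$.
\end{proposition}

\begin{proof}
Put $\Psi(\omega)=q(\omega)^{-n^2}\omega^{d+1}\widehat R(n\omega)=\sum_j\beta_j\omega^j$, so that $\beta_0=\gamma$. We claim that $|\beta_j|\le(C\sqrt n)^j\gamma$ for all $j\ge1$.

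By Proposition~\ref{prop:crude}, $|\Psi|\le e^{Cn}\gamma$ on the circle $|\omega|=n^{-1/2}$. Cauchy's estimate proves the claim for $j>n/10$.

For $j\le n/10$, Lemma~\ref{lem:fourier} gives
\[
\beta_j=\kappa\int_V\frac{[\omega^j]f(\omega,\eta)}{\prod_e(1+i\eta_e)}\,d\eta,\qquad f(\omega,\eta)=\prod_e\frac{q(\omega+i\omega\eta_e)}{q(\omega)} .
\]
Let $L=\max(1,\|\eta\|)$ and $|\omega|\le c/(L\sqrt n)$. The terms of $\log f$ that are linear in $\eta$ cancel, because $\sum_e\eta_e=0$. So for $c$ small,
\[
\log|f|\le C|\omega|^2\sum_e\eta_e^2\le\frac1n\sum_e\log(1+\eta_e^2).
\]
By Cauchy's estimate the integrand is at most $(CL\sqrt n)^jE_{1/2-1/n}$ in absolute value. Lemmas~\ref{lem:tail}(b) and~\ref{lem:lower} complete the proof of the claim.

Finally, for $s=n\omega$ we have $e^{ns/2}\widehat R(s)=M(\omega)q(\omega)^N\Psi(\omega)$, and $q(\omega)^N=1+O(n|\omega|^2)$.
\end{proof}

\begin{theorem}\label{thm:todd}
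There is a $\delta_1>0$ such that \eqref{eq:star} holds for large $n$ and $0\le\sigma\le\delta_1\sqrt n$.
\end{theorem}

\begin{proof}
By continuity we may assume $\sigma>0$. Since $H$ vanishes at $-1,\dots,1-n$, the series $R$ may be summed over all positive $u\in\frac n2+\ZZ$. Poisson summation gives
\[
R(-e^{-\sigma})=\sum_{m\in\ZZ}e^{ns_m/2}\widehat R(s_m),\qquad s_m=n\omega_m .
\]
Let $s_*=2\delta_1\sqrt n$. If $\delta_1$ is small, Proposition~\ref{prop:Rhat} shows that each term with $|s_m|\le s_*$ equals $\gamma M(\omega_m)$ with relative error at most $1/10$. The terms $m=0,-1$ thus give $2\gamma\re M(\omega_0)$ with error at most $\gamma|M(\omega_0)|/5$. It remains to show that the other terms add up to $o(\gamma|M(\omega_0)|)$.

We have
\begin{equation}\label{eq:sinh}
|\sinh((r+i\mu)/2)|^2=\sinh^2(r/2)+\sin^2(\mu/2).
\end{equation}
So for $m\ne0,-1$ with $|s_m|\le s_*$, we get $|\sinh(\omega_m/2)|\ge(1+c/n)|\sinh(\omega_0/2)|$. Hence $|M(\omega_m)|\le e^{-cn}|M(\omega_0)|$, and there are fewer than $n$ such $m$.

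For the remaining terms we use $\sum_{|s_m|>s_*}|s_m|^{-k}\le Cs_*^{1-k}$, valid for $k\ge2$. The exponent $k=1$ occurs only if $\alpha_d=H(-n/2)$ is nonzero. In that case $n$ is odd, so the factors $e^{ns_m/2}$ alternate in sign, and grouping consecutive terms gives the same bound. By Proposition~\ref{prop:crude}, these terms contribute at most
\[
Ce^{n\sigma/2}\alpha_0d!\,s_*^{-d}e^{Cn}.
\]
On the other hand $|2n\sinh(\omega_0/2)|\le2s_*/3$, so $\gamma|M(\omega_0)|\ge e^{n\sigma/2}\alpha_0d!\,(2s_*/3)^{-d-1}$. The ratio of the two bounds tends to $0$.
\end{proof}

\section{The torus integral and the middle range}\label{sec:torus}

\subsection{Background on the torus integral}

Let $\mathbb T$ be the set of matrices $\psi=(a_i+b_j)$ with entries in $\RR/2\pi\ZZ$ and trace $\pi$. It is a coset of the torus $V/2\pi(V\cap\ZZ^{n\times n})$, and its invariant probability measure is locally $\kappa$ times the Euclidean measure on $V$. For an integer matrix $X$, the average of $e^{i\langle X,\psi\rangle}$ over $\mathbb T$ is $(-1)^t$ if all margins of $X$ equal $t$, and is $0$ otherwise. So with $r=\sigma/n>0$,
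\begin{equation}\label{eq:torus}
R(-e^{-\sigma})=\int_{\mathbb T}\prod_e\bigl(1-e^{-r+i\psi_e}\bigr)^{-1}d\psi .
\end{equation}

\subsection{The local integrals}

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For a large constant $L$ define
\[
I(\omega,\lambda)=\kappa\lambda^N\int_V\frac{\chi(\|\eta\|/L)}{\prod_e2\sinh\bigl((\omega+i\lambda\eta_e)/2\bigr)}\,d\eta .
\]

\begin{lemma}\label{lem:local}
For every sufficiently large $L$ there is a $\delta\in(0,1)$ with the following property. Let $0<|\omega|\le\delta/2$ and $y=2\sinh(\omega/2)$, and suppose $|\lambda/y-1|\le\delta$. Then, uniformly,
\[
e^{n^2\omega/2}I(\omega,\lambda)=\gamma M(\omega)\bigl(1+O_L(|\omega|)+o(1)\bigr).
\]
\end{lemma}

\begin{proof}
Write $\lambda=\zeta y$, and put
\[
g(x)=e^{i\zeta\cosh(\omega/2)x}\,\frac{\sinh(\omega/2)}{\sinh((\omega+i\lambda x)/2)} .
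\]
Since $\sum_e\eta_e=0$, the integrand of $I$ is $\chi(\|\eta\|/L)\,y^{-n^2}\prod_eg(\eta_e)$.

For real $|x|\le2L$ the function $g$ is holomorphic in $(\omega,\zeta)$ near $(0,1)$, where it equals $e^{ix}/(1+ix)$. Also $g(0)=1$ and $g'(0)=0$, so $x^{-2}\log|g(x)|$ is continuous. By compactness there is a $\delta$ such that
\begin{equation}\label{eq:g}
|g(x)|\le(1+x^2)^{-1/3}\qquad\text{for }|x|\le2L,\ |\omega|\le\delta,\ |\zeta-1|\le\delta .
\end{equation}

We first move $\lambda$ to $y$. For holomorphic $F$, integration by parts along rays gives
\[
\frac{\partial}{\partial\lambda}\int_V\lambda^NF(\lambda\eta)\,\chi\Bigl(\frac{\|\eta\|}L\Bigr)d\eta
=-\lambda^{N-1}\int_VF(\lambda\eta)\,\frac{\|\eta\|}L\,\chi'\Bigl(\frac{\|\eta\|}L\Bigr)d\eta .
\]
The last integrand is supported on $L\le\|\eta\|\le2L$. By \eqref{eq:g} and Lemma~\ref{lem:tail}(a),
\[
|I(\omega,\lambda)-I(\omega,y)|\le(C/L)^{(n-1)/2}\,\Gamma\,|y|^{-d-1}.
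\]
For large $L$ this is $o(\gamma|y|^{-d-1})$.

Now let $\zeta=1$. Then $I(\omega,y)=y^{-d-1}\Phi(\omega)$, where
\[
\Phi(\omega)=\kappa\int_V\chi(\|\eta\|/L)\prod_eg(\eta_e)\,d\eta
\]
is holomorphic for $|\omega|\le\delta$. With this choice of $\lambda$ we have $\log g(x)=-x^2/2+g_3x^3+O(x^4)$ near $0$, with $g_3$ bounded. The quadratic term does not depend on $\omega$, even for complex $\omega$. Laplace's method and \eqref{eq:g} give
\[
\sqrt p\int_{-2L}^{2L}|g|^p=\sqrt{2\pi}\,\bigl(1+O_L(1/p)\bigr),\qquad p=n^2/N,
\]
because the term of order $p^{-1/2}$ is odd in $x$. By Theorem~\ref{thm:BL}, $|\Phi|\le C_L\Gamma$ on the whole disc. Cauchy's estimate then gives $\Phi(\omega)=\Phi(0)+O_L(|\omega|\Gamma)$ for $|\omega|\le\delta/2$. Finally $\Phi(0)=\gamma+o(\Gamma)$, by Lemma~\ref{lem:fourier} with $j=0$ and Lemma~\ref{lem:tail}(a). Since $\Gamma\le\gamma$, the lemma follows.
\end{proof}

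\subsection{Assembling the local integrals}

\begin{theorem}\label{thm:torus}
For every $\delta_1>0$ there is a $\delta_2>0$ such that \eqref{eq:star} holds for large $n$ and $\delta_1\sqrt n\le\sigma\le\delta_2n$.
\end{theorem}

\begin{proof}
We choose $L$ large in terms of $\delta_1$, then $\delta$ as in Lemma~\ref{lem:local}, and then $\delta_2$ small in terms of $L$ and $\delta$. Write $\omega_m=r+i\mu_m$, and let $\mathcal M=\{m:|\mu_m|\le\delta r/4\}$. For large $n$ this set contains $0$ and $-1$.

For $m\in\mathcal M$ consider the chart $\psi_e=-\mu_m-r\eta_e$, where $\eta\in V$ and $\|\eta\|\le2L$, with the cutoff $\chi(\|\eta\|/L)$. Since $r\le\delta_2$, these charts are injective and disjoint. The $m$th chart contributes $e^{n^2\omega_m/2}I(\omega_m,r)$ to \eqref{eq:torus}. By Lemma~\ref{lem:local} this equals $\gamma M(\omega_m)(1+O_L(r)+o(1))$. By \eqref{eq:sinh},
\[
|M(\omega_m)|\le e^{-cm(m+1)/r^2}|M(\omega_0)|\qquad(m\in\mathcal M).
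\]
So for small $\delta_2$ the charts together contribute $2\gamma\re M(\omega_0)$, with error at most $\gamma|M(\omega_0)|/2$.

It remains to bound the integral over the set where no cutoff equals $1$. Take $\psi_e\in[-\pi,\pi]$, and put $P(\psi)=\prod_e\bigl(1+(\psi_e/2r)^2\bigr)^{-1/4}$. By \eqref{eq:sinh}, the integrand of \eqref{eq:torus} has absolute value at most $M(r)\,r^{-N}P(\psi)^2$. We bound one factor $P$ pointwise and integrate the other.
\begin{itemize}
\item If $\|\psi\|>Lr/2$, then $P\le(L/12)^{-(n-1)/2}$ by \eqref{eq:large}.
\item If $\|\psi\|\le Lr/2$, then $\psi$ lies in $U$ as a real matrix. So $\psi_e=-\mu_m-r\eta_e$ for some $m$ and some $\eta\in V$ with $\|\eta\|\le L$. Necessarily $m\notin\mathcal M$, so $\sum_e\psi_e^2\ge(n\delta r/4)^2$. Hence $P\le e^{-c_Ln^2}$, which for large $n$ is smaller than the previous bound.
\end{itemize}

The graph $K$ contains $k=\lfloor n/2\rfloor$ edge-disjoint Hamiltonian paths. The odd-numbered edges of such a path form a perfect matching, on which the entries of $\psi$ add up to $\pi$. If we drop the first edge of the path, the remaining $N$ entries are independent and uniform on $\mathbb T$. H\"older's inequality gives
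\[
\int_{\mathbb T}P\le\Bigl(\frac1{2\pi}\int_\RR\bigl(1+(x/2r)^2\bigr)^{-k/4}dx\Bigr)^N\le(Cr/\sqrt n)^N .
\]
So the remaining part of the integral is at most $(C/L)^{(n-1)/2}\,\Gamma M(r)$.

By \eqref{eq:sinh} once more,
\[
M(r)\le e^{\pi^2n^2/(2\sigma^2)}|M(\omega_0)|\le e^{5n/\delta_1^2}|M(\omega_0)|.
\]
For $L$ large in terms of $\delta_1$, the remaining part is therefore $o(\gamma|M(\omega_0)|)$.
\end{proof}

\section{Counting the sign changes}\label{sec:count}

We have $\re M(\omega_0)=|M(\omega_0)|\cos\pi\Theta(\sigma)$, where the \defn{phase} is
\[
\Theta(\sigma)=\frac{d+1}{\pi}\arg\bigl(1-e^{-(\sigma+\pi i)/n}\bigr)-\frac{n-1}{n}.
\]
This function is continuous and strictly decreasing on $[0,\infty)$, and its limit at infinity is negative. Its value at $0$ is exactly the number of sign changes we need:
\[
\Theta(0)=(d+1)\frac{n-1}{2n}-\frac{n-1}n=\frac{(n-1)(n-2)}2=D .
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
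By Theorems~\ref{thm:todd} and~\ref{thm:torus}, the estimate \eqref{eq:star} holds for $0\le\sigma\le\delta_2n$. Choose $\Lambda\ge1$ with $\log(1+1/\Lambda)<\delta_2$. Let $T$ and $x_1,\dots,x_T$ be as in Theorem~\ref{thm:first}, and put $x_0=0$. For $T<k\le D$ define $\sigma_k$ by $\Theta(\sigma_k)=k$, and put $x_k=e^{-\sigma_k}$. Then $x_{T+1}<\dots<x_D=1$.

For $r$ in a compact subset of $(0,\infty)$ we have
\[
\Theta(nr)=\frac{n-2}{e^r-1}-1+O(1/n).
\]
It follows that $x_{T+1}=(1+o(1))\bigl(\frac{T+2}{n+T}\bigr)^n$. In particular $\sigma_{T+1}\le\delta_2n$, and
\[
\frac{x_{T+1}}{x_T}\to\exp\Bigl(\frac1{\Lambda(1+\Lambda)}\Bigr)>1 .
\]
So $0=x_0<x_1<\dots<x_D=1$.

For all $k$ we have $(-1)^kR(-x_k)>0$. This is trivial for $k=0$, is Theorem~\ref{thm:first} for $1\le k\le T$, and follows from \eqref{eq:star} for $k>T$. Hence $h_n^*$ has $D$ distinct zeros in $(-1,0)$. Their reciprocals are $D$ further zeros, and $\deg h_n^*=2D$.
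\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Ultra log-concavity follows from Newton's inequalities. Pairing reciprocal zeros gives $h_n^*=\prod_{k=1}^D\bigl((1+z)^2+g_kz\bigr)$ with all $g_k>0$. So all $\gamma$-coefficients are positive.

There is exactly one zero between $-x_k$ and $-x_{k-1}$. So for fixed $\sigma>0$, the number of zeros in $(-e^{-\sigma},0)$ is $\Theta(\sigma)+O(1)$. Finally $\Theta(\sigma)/2D\to\frac1\pi\arctan(\pi/\sigma)$, which is the tail of the stated Cauchy law.
\end{proof}

\section{Further directions}\label{sec:further}

\subsubsection*{The threshold}
What is the largest $n$ for which $h_n^*$ has a nonreal zero? The ratio $r_0/r_1=H(1)^2/H(2)$ grows only like $\sqrt n$, which suggests that the two zeros nearest the origin are the last to become real. Our proof also leaves open whether $h_n^*$ is log-concave for every $n$.

\subsubsection*{A combinatorial interpretation}
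In \cite{GMPTY} the $h^*$-polynomial is read off from a shelling given by the $s$-weak order. It would be interesting to find a triangulation of $B_n$ that explains the positivity of the $\gamma$-coefficients. Any such explanation must fail for $n=3$.

\subsubsection*{Ehrhart positivity}
Our estimates do not control $H(t)$ at small noninteger values of $t$. They therefore do not decide whether all coefficients of $H$ are positive.

\end{document}
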